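# Sums of two squares are Poisson distributed at almost all scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the sums of two squares, and the values of any primitive positive definite binary quadratic form, have Poisson statistics at their mean spacing, at almost all scales. This covers counts in short intervals, correlations of every order, and consecutive gaps. The Poisson law was previously known only under a Hardy–Littlewood type conjecture. We also find the limiting law of the number of lattice points in circular annuli of area comparable to the mean spacing. As a corollary, every admissible pattern of residue classes is taken by a positive proportion of runs of consecutive sums of two squares.

## 1. Introduction

Let $f$ be a primitive positive definite integral binary quadratic form, and let $S_f=\{s_1<s_2<\cdots\}$ be its set of positive values. By Landau and Bernays [Be], $S_f$ has $\sim Bx/\sqrt{\log x}$ elements up to $x$, for some $B>0$. Its mean spacing is therefore
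$$H(x)=\sqrt{\log x}/B .$$
An annulus $x<f\le x+h$ with $h=o(H(x))$ typically contains no lattice point. So $h\asymp H(x)$ is the first range in which the lattice point count can have a nondegenerate distribution. In this range $S_f$ is conjectured to behave like a Poisson process [CK, FKR].

### Previous results

* **Thin annuli.** Bleher and Lebowitz [BL] computed the variance of the lattice point count. Hughes and Rudnick [HR] proved a Gaussian law when the width shrinks more slowly than any power of the radius. Yiasemides [Y] computed the variance down to the local regime for rational ellipses over $\mathbb F_q[T]$. He points to higher moments and to the classical setting as further problems.
* **Intervals longer than the mean spacing.** When $h/H(x)\to\infty$, Hooley [Ho] found the order of magnitude of the number of sums of two squares in almost all intervals $(x,x+h]$. Matomäki and Radziwiłł [MR] found the asymptotic.
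* **The mean spacing.** Freiberg, Kurlberg and Rosenzweig [FKR] deduced the Poisson law for $x^2+y^2$ from a $k$-tuple conjecture for all $k$. Heimrath [He] recently extended the conditional law for counts to all $f$. Walsh [Wa] indicates that recent methods should give the two-point correlations of sums of two squares, but the Poisson law involves all orders.
* **Residue classes.** Every admissible pattern of classes is expected to occur with positive density among consecutive sums of two squares [DDNS]. Kimmel and Kuperberg showed that every pattern of length three occurs infinitely often [KK1]. They obtained positive density for patterns made of two constant blocks of reduced classes, to odd squarefree moduli [KK2].

### New results

Say that a bounded measurable function $A(Y)$ tends to $A_\infty$ **at almost all scales** if
$$\lim_{W\to\infty}\limsup_{X\to\infty}\frac1{\log W}\int_{X/W}^X|A(Y)-A_\infty|\,\frac{dY}Y=0. \tag{1}$$
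This implies that $A(Y)\to A_\infty$ as $Y\to\infty$ outside a set of logarithmic density zero.

**Theorem 1.** *The following limits hold at almost all scales.*

*(a) Let $I_1,\dots,I_k$ be disjoint bounded intervals and $j_1,\dots,j_k\ge0$ integers. The proportion of $x\in[0,Y]$ for which each $x+H(Y)I_i$ contains exactly $j_i$ elements of $S_f$ tends to*
$$\prod_{i=1}^k e^{-|I_i|}\frac{|I_i|^{j_i}}{j_i!}.$$

*(b) Fix a modulus $g$. Each class $c \bmod g$ that meets $S_f$ has a relative density $\mu(c)>0$ in $S_f$. Let $c_0,\dots,c_k$ be such classes, and let $\tau_1,\dots,\tau_k>0$. The proportion of $s_n\le Y$ with*
$$s_{n+i}\equiv c_i \pmod g\quad(0\le i\le k),\qquad s_{n+i}-s_{n+i-1}\le\tau_iH(Y)\quad(1\le i\le k)$$
*tends to $\prod_{i=0}^k\mu(c_i)\prod_{i=1}^k(1-e^{-\tau_i})$.*

If $A_\infty>0$ in (1), then for some fixed $W$ and all large $X$, the interval $[X/W,X]$ contains a $Y$ with $A(Y)>A_\infty/2$. This gives a consequence with no exceptional scales.

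**Corollary 2.** *Every pattern $c_0,\dots,c_k$ as above is taken by $s_n,\dots,s_{n+k}$ for a set of $n$ of positive lower natural density. For any $0\le\alpha<\beta$, the same is true of the condition $\alpha<(s_{n+1}-s_n)/\sqrt{\log s_n}<\beta$.*

We can also count lattice points with multiplicity. Let $\Phi$ be the standard normal distribution function.

**Theorem 3.** *Let $f=x^2+y^2$, $\tau>0$, $z\in\mathbb R$ and $\ell=\frac12\log\log Y$. At almost all scales, the proportion of $x\in[0,Y]$ with*
$$\#\{(a,b)\in\mathbb Z^2: x<a^2+b^2\le x+\tau H(Y)\}\le 2^{\ell+z\sqrt\ell}$$
*tends to $\exp(-\tau(1-\Phi(z)))$.*

We do not prove these limits at every scale, and we obtain no rate of convergence.

### The method

We never evaluate a correlation at fixed shifts. Instead, suppose that an element $m$ is correlated with its neighbours. Multiply $m$ by many split primes to obtain $n$. For many divisors $d$ of $n$, the nearby multiples of $d$ then carry information about the position of $n$.

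Divisors of different sizes reveal different binary digits of that position. They are so numerous that a small random sample of the nearby points supplies all of this information. The sample thus confines many points to a very small set of positions and divisors. An upper bound sieve of large fixed dimension shows that this is impossible.

Several ingredients have precedents. Dilation invariance under logarithmic averaging was exploited by Tao [T], and statements at almost all scales appear in [TT]. Composite dilations and integers with unusually many prime factors are used for two-point correlations in [P, O]. The sampling step is inspired by hypergraph containers [BMS, ST]. Lemma 6 is in the spirit of Maier and Tenenbaum [MT].

## 2. A general theorem and a sieve bound

Let $\mathcal I$ and $\mathcal Q$ be disjoint sets of primes such that, for some $\kappa,\theta>0$,
$$\sum_{p\in\mathcal I,\,p\le z}\frac1p=\kappa\log\log z+O(1),\qquad \sum_{q\in\mathcal Q,\,q\le z}\frac1q=\theta\log\log z+\text{const}+o(1).$$
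Let $H(x)$ be a positive constant multiple of $(\log x)^\kappa$, and put
$$\mathcal A=\{n\ge1: \text{there is no } p\in\mathcal I \text{ with } p\,\|\,n\}.$$
A *$\mathcal Q$-number* is a product of primes from $\mathcal Q$. A set is *negligible* if it has $o(x/H(x))$ elements up to $x$. Call $S\subset\mathcal A$ *admissible with intensity $\mu>0$* if it satisfies the following two conditions.

**(D)** For each $q\in\mathcal Q$, the set $\{n:1_S(qn)\ne1_S(n)\}$ is negligible.

**(M)** $\displaystyle\lim_{T\to\infty}\limsup_{X\to\infty}\frac1X\int_X^{2X}\Big|\frac{\#(S\cap(x,x+TH(X)])}T-\mu\Big|\,dx=0.$

**Theorem 4.** *Let $S_0,\dots,S_k$ be admissible sets, not necessarily distinct, with intensities $\mu_i$. Let $I_0,\dots,I_k$ be bounded intervals. At almost all scales,*
$$\frac1Y\int_0^Y\#\{(n_0,\dots,n_k)\text{ distinct}: n_i\in S_i\cap(x+H(Y)I_i)\}\,dx\longrightarrow\prod_{i=0}^k\mu_i|I_i|.$$

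In Sections 2–5, $X\to\infty$ along a sequence, and $W=W(X)\to\infty$ with $W\le\log X$. We write $H=H(X)$, and $\nu$ is the probability measure $dx/(x\log W)$ on $[X/W,X]$. A starred sum runs over distinct variables.

**Lemma 5.** *There is a constant $C$ with the following property. Fix $k\ge1$, reals $t_i$, $\mathcal Q$-numbers $r_i$ and integers $c_i$, for $1\le i\le k$. Let $U(x)$ count the $k$-tuples of distinct $n_i\in\mathcal A$ with*
$$n_i\equiv c_i\pmod{r_i},\qquad (n_i-x)/H\in[t_i,t_i+1].$$
*For all large $X$ and all $X^{1/2}\le Y\le X^2$,*
$$\frac1Y\int_Y^{2Y}U(x)\,dx\le\frac{(Ck)^{2k}}{r_1\cdots r_k}.$$
*The same bound holds for $\int U\,d\nu$.*

*Proof.* Write $n_i=n+h_i$ with $n=\lfloor x\rfloor$, and fix the class of $n$ modulo $r=\prod r_i$. Each $h_i$ then runs over a progression of modulus $r_i$ with $\sim H/r_i$ terms.

Fix distinct $h_i$ and put $z=Y^{1/(40k)}$. For each $p\in\mathcal I$ with $2k^2<p\le z$, remove those $n$ for which $p\,\|\,n+h_i$ for some $i$. They form a union of classes modulo $p^2$, of density $\varrho(p)$ satisfying
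$$\frac kp-\frac k{p^2}-\sum_{i<j}\frac{1_{p\mid h_i-h_j}}p\le\varrho(p)\le\frac kp.$$
Selberg's sieve leaves at most $Y/(rG)+O(Y^{3/5})$ values of $n$, where
$$G=\sum_{d\le Y^{1/10}}\prod_{p\mid d}\frac{\varrho(p)}{1-\varrho(p)}$$
and $d$ runs over squarefree products of the sifting primes.

Form a random $d$ by including each $p$ independently with probability $\varrho(p)$. Then $\mathbb E\log d\le2k\log z=\frac1{20}\log Y$, so Markov's inequality gives $G\ge\frac12\prod_p(1-\varrho(p))^{-1}$. Hence
$$\frac1G\le\Big(\frac{C'k^2}H\Big)^k\prod_{i<j}u(h_i-h_j),\qquad u(h)=\exp\Big(\sum_{p\mid h,\ p\in\mathcal I,\ p>2k^2}\frac1p\Big).$$
The product over $i<j$ is at most $1+\sum_{i<j}u(h_i-h_j)^{k^2}$. Moreover $u(h)^{k^2}\le\prod(1+2k^2/p)$, over the same primes $p\mid h$.

Expand this last product and average over the nonzero $h$ in one of our progressions, whose modulus has no prime factor in $\mathcal I$. The rounding errors total $(\log H)^{O_k(1)}=o(H)$. So the mean is at most $\prod_{p>2k^2}(1+2k^2/p^2)+o(1)\le3$.

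Summing over the $h_i$ and over the classes modulo $r$ proves the first bound. The second follows by dyadic decomposition, after enlarging $C$. ∎

## 3. Random divisors

Fix $k\ge1$. Fix $\Lambda=\lambda+1$ with $\frac\theta2\log\Lambda\ge4k+3$, and fix $y_0\ge4\Lambda$. For large $y$ put
$$\mathcal R=\mathcal Q\cap(y_0,y],\qquad K=\log y,\qquad L=\sum_{q\in\mathcal R}\frac1q=\theta\log K+O(1).$$
For a squarefree product $a$ of primes from $\mathcal R$, define a probability distribution on the divisors $d$ of $a$ by
$$\pi_a(d)=\lambda^{\omega(d)}\Lambda^{-\omega(a)}.$$

Form coprime squarefree random integers $b,d$ as follows. Independently for each $q\in\mathcal R$, put $q$ in $b$ with probability $(q-1)/q^2$, in $d$ with probability $\lambda(q-1)/q^2$, and otherwise in neither. Given $a=bd$, the law of $d$ is $\pi_a$.

**Lemma 6.** *For every $\delta>0$ there is a positive integer $C_1$ such that, for all large $y$, with probability at least $1-\delta$,*
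$$d\ne a,\qquad a\le y^{C_1},\qquad \pi_a(d)\le K^{-4k-2},\qquad \sum_{\substack{d'\mid a\\ d/2\le d'\le2d}}\pi_a(d')\le\frac{C_1}K. \tag{2}$$

*Proof.* Let $b_z$ count the prime factors of $b$ exceeding $z$. Let $\mathcal G$ be the event that
$$b_z\ge\tfrac\theta2\log(K/\log z)-C' \tag{3}$$
for all $2\le z\le y$. When $\log z=Ke^{-i}$, the variable $b_z$ is a sum of independent indicators with mean $\theta i+O(1)$. Markov's inequality for $e^{-b_z}$ shows that (3) fails at this $z$ with probability $\ll e^{-C'-\theta i/10}$. Summing over integers $i$ and using monotonicity in $z$, we get $\mathbb P(\mathcal G)\ge1-\delta/3$ for large $C'$.

On $\mathcal G$ we have $b>1$ and $\pi_a(d)\le\Lambda^{-\omega(b)}\ll K^{-4k-3}$. Also $\mathbb E\log a\ll K$. This deals with the first three conditions.

Let $d'$ be a conditionally independent copy of $d$, given $a$. By Markov's inequality, the fourth condition will follow from
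$$\mathbb P\big(\mathcal G,\ |\log(d'/d)|\le1\big)\ll1/K. \tag{4}$$
Let $\mathcal G_z$ be the event that (3) holds at $z$ and that $d,d'$ agree at all primes above $z$. They agree at a given prime factor of $b$ with probability $1/\Lambda$. Hence $\mathbb P(\mathcal G_z)\ll(\log z/K)^2$. In particular, the case $d=d'$ contributes $O(K^{-2})$ to (4).

Otherwise let $q$ be the largest prime at which $d,d'$ disagree. Say $z<q\le z^2$, with $z=2^{2^j}$. Let $D_w$ be the contribution of the primes below $w$ to $\log(d'/d)$. Three independent events must occur:

* the event $\mathcal G_q$;
* disagreement at $q$, which has probability at most $2/q$;
* the inequality $\big||D_q|-\log q\big|\le1$.

Independently of $D_q$, there is no disagreement in $[q,z^2)$ with probability $\gg1$, and then $D_{z^2}=D_q$. So, in bounding the probability of the third event, we may replace $D_q$ by $D_{z^2}$ at the cost of a constant factor. By Chebyshev's prime bound, the range $z<q\le z^2$ therefore contributes
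$$\ll\Big(\frac{\log z}K\Big)^2\,\mathbb E\sum_{\substack{q>z\\ ||D_{z^2}|-\log q|\le1}}\frac1q\ll\frac{\log z}{K^2}.$$
Summing over $z=2^{2^j}\le y$ proves (4). ∎

We call a pair $(a,d)$ *good* if it satisfies (2).

## 4. A point can be moved independently of its neighbours

This section is the core of the paper. Its only arithmetic inputs are Lemma 5 and invariance under $\mathcal Q$.

**Proposition 7.** *Let $k\ge1$ and let $S_0,\dots,S_k\subset\mathcal A$, possibly depending on $X$. Suppose that for each $q\in\mathcal Q$, once $X$ is large, $1_{S_i}(qn)=1_{S_i}(n)$ for all $i$ and $n$. Suppose also that*
$$\Sigma:=\sum_{m\in S_0\cap(X/W,X]}\frac1m\gg\frac{\log W}H.$$
*Choose $\mathbf m_0\in S_0\cap(X/W,X]$ at random, with $\mathbb P(\mathbf m_0=m)=1/(\Sigma m)$. Let $F\ge0$ be a compactly supported Lipschitz function on $\mathbb R^k$, and put*
$$\Psi_u(m)=\sum_{m_i\in S_i\setminus\{m\}}^{*}F\Big(\frac{m_1-m}H-u,\dots,\frac{m_k-m}H-u\Big).$$
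*Then $\mathbb E\Psi_0(\mathbf m_0)-\mathbb E\Psi_u(\mathbf m_0)\to0$ for every fixed $u\in\mathbb R$.*

*Proof.* Put $G=\Psi_0-\Psi_u$ and suppose the conclusion fails. Pass to a subsequence and, if necessary, translate $F$ and replace $u$ by $-u$. We may then assume that
$$\mathbb EG(\mathbf m_0)\ge\varepsilon>0.$$

We choose parameters in the following order.

1. Fix $\Lambda$ as in Section 3.
2. Fix a small $\delta\in(0,1/3)$. Put $y_0=\max(4\Lambda,1/\delta)$ and $h=\lceil\log_2(1/\delta)\rceil$, and take $C_1$ from Lemma 6.
3. Fix a large integer $J$.
4. Take $y=2^{2^i}$ with $i$ large.
5. Let $X\to\infty$.

Thus $o(1)$ denotes a quantity that tends to zero when first $X\to\infty$ and then $y\to\infty$. Constants in $O(\cdot)$ and $O_\delta(\cdot)$ do not depend on $J$ or $y$. Put
$$P=y^{C_1},\qquad M=P^5,\qquad\mathcal P=\mathcal Q\cap(P^2,P^3],\qquad\mathcal L=\sum_{p\in\mathcal P}\frac1p\asymp1.$$

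### Step 1. Consequences of the sieve

Let $F$ be supported in $[-T_0,T_0]^k$. Define the set of neighbours of $m$ by
$$\mathcal N(m)=\{m'\in\mathcal A:0<|m'-m|\le(T_0+|u|+1)H\}.$$
Fix $\mathcal Q$-numbers $r,R,R'$ with $(r,R)=1$. We have $\mathbb P(r\mathbf m_0=m)\le r1_{r\mid m}/(\Sigma m)$. Also, each $m$ lies in $[x,x+H]$ for a set of $x$ of measure $H$. Applying Lemma 5 on $O(\log W)$ dyadic ranges gives, for large $X$,
$$\mathbb E|\mathcal N(r\mathbf m_0)|^j\ll_j1, \tag{5}$$
$$\mathbb E\Big[1_{r\mathbf m_0\equiv c\ (R)}\,\#\{m'\in\mathcal N(r\mathbf m_0):m'\equiv c'\ (R')\}\Big]\ll\frac1{RR'}. \tag{6}$$
The constants are independent of $r,R,R'$.

A single dyadic range contributes only $O(1/\log W)$ to these expectations. So the invariance of $S_0$ gives, for any $|\varphi|\ll1+|\mathcal N|^k$,
$$\mathbb E\varphi(r\mathbf m_0)-r\,\mathbb E[\varphi(\mathbf m_0)1_{r\mid\mathbf m_0}]\to0\qquad(X\to\infty). \tag{7}$$
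In particular $\mathbb P(r\mid\mathbf m_0)\to1/r$. Hence the valuations of $\mathbf m_0$ at the primes of $\mathcal Q$ are asymptotically independent and geometric.

### Step 2. A random multiple

Choose $\mathbf p_1,\dots,\mathbf p_J\in\mathcal P$ independently of each other and of $\mathbf m_0$, with $\mathbb P(\mathbf p_j=p)=1/(\mathcal Lp)$. Form $\mathbf d$ by including each $q\in\mathcal R$ with $q\nmid\mathbf m_0$ independently, with probability $\lambda/q$. Put
$$\mathbf m=\mathbf p_2\cdots\mathbf p_J\,\mathbf m_0,\qquad\mathbf n=\mathbf d\,\mathbf p_1\mathbf m.$$
Let $a(n)$ be the product of the $q\in\mathcal R$ with $q\,\|\,n$. Put $\mathbf b=a(\mathbf m)$ and $\mathbf a=a(\mathbf n)=\mathbf b\mathbf d$. As $X\to\infty$, the law of $(\mathbf b,\mathbf d)$ tends to the law in Section 3.

We first check that the bias survives in $\mathbf m$:
$$\mathbb EG(\mathbf m)\ge\varepsilon-o(1). \tag{8}$$
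By (7), the left side is $\mathbb E[G(\mathbf m_0)w_y(\mathbf m_0)]+o(1)$, where
$$w_y(m)=\mathcal L^{1-J}\#\{(p_2,\dots,p_J)\in\mathcal P^{J-1}:p_2\cdots p_J\mid m\}.$$
The sets $\mathcal P$ for different $y=2^{2^i}$ are disjoint. So in the limit $X\to\infty$, the variables $w_y(\mathbf m_0)-1$ are orthogonal, with second moments $O_J(1)$. Pass to a subsequence of $X$ along which every $\mathbb E[G(\mathbf m_0)(w_y(\mathbf m_0)-1)]$ converges. By (5) and Bessel's inequality, the limits are square summable over $y$. This proves (8).

Put $D_0=P^{3J}\prod_{q\in\mathcal R}q$. If $n\in S_0\cap(D_0X/W,X]$, $p_1\cdots p_J\mid n$ and $d\mid a(n)$, then
$$\mathbb P\big(\mathbf n=n,\ (\mathbf p_j)=(p_j),\ \mathbf d=d\big)=\frac{\lambda^{\omega(d)}}{\Sigma\,\mathcal L^J\,n}\prod_{q\in\mathcal R,\ q\nmid n}\Big(1-\frac\lambda q\Big). \tag{9}$$
From now on we condition on $D_0X/W<\mathbf n\le X$. This event has probability tending to $1$ as $X\to\infty$, so by (5) the preceding estimates remain valid. By (9), **the law of $\mathbf d$, given $\mathbf n$ and the $\mathbf p_j$, is exactly $\pi_{\mathbf a}$.**

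### Step 3. A window and a small sample

Let $\omega^*(n)$ count the primes of $\mathcal R\cup\mathcal P$ that divide $n$. Call $n$ *typical* if $|\omega^*(n)-\Lambda L|\le L^{2/3}$. By Chebyshev's inequality, $\mathbf n$ is typical with probability $1-o(1)$. Put
$$\rho=\Lambda^{-\Lambda L}e^{\lambda L},\qquad V=\rho M,$$
so that $K^{-O(1)}\le\rho\le1$.

Among all residue classes modulo $\prod_{q\in\mathcal R\cup\mathcal P}q$, the proportion of typical classes is at most
$$\Lambda^{-\Lambda L+L^{2/3}}\prod_{q\in\mathcal R\cup\mathcal P}(1+\lambda/q)\le\rho K^{o(1)}. \tag{10}$$
For typical $n$ we have $\sum_{q\in\mathcal R,\,q\mid n}1/q\ll\log L$. So summing (9) gives
$$\mathbb P(\mathbf n=n)\ll\frac{(\omega^*(n)/\mathcal L)^J\,\Lambda^{\omega^*(n)}\,e^{-\lambda L+O(\log L)}}{\Sigma n}\le\frac{K^{o(1)}}{\rho\Sigma n}. \tag{11}$$

Given a real $x$, define the *position* of an integer $n$ to be $t(n)=\lfloor(n-x)/H\rfloor$. Let $\mathcal V(x)$ be the set of typical $n\in\mathcal A$ with $-M\le t(n)<2M$. By (10) and Lemma 5,
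$$\int|\mathcal V(x)|^2\,d\nu\le K^{o(1)}V^2. \tag{12}$$

Put $\mathbf x=\mathbf n-\xi H$, where $\xi$ is uniform on $[0,M)$ and independent of everything else. Let $\mathbf t=\lfloor\xi\rfloor$ be the position of $\mathbf n$. By (11), for any $\varphi\ge0$,
$$\mathbb E\big[1_{\mathbf n\text{ typical}}\,\varphi(\mathbf x,\mathbf n)\big]\le\frac{K^{o(1)}}V\int\sum_{\substack{n\in\mathcal V(x)\\0\le t(n)<M}}\varphi(x,n)\,d\nu(x). \tag{13}$$

Form a sample $\mathcal T\subset\mathcal V=\mathcal V(\mathbf x)$ by keeping each element independently with probability $\eta=K^{-4}$. Given $\mathbf x$, the sample is independent of all earlier variables.

The *label* of $n\in\mathcal V$ records its position, its prime factors in $\mathcal R\cup\mathcal P$, and which of $S_1,\dots,S_k$ contain it. The *code* of $\mathcal T$ is its multiset of labels. Call a code *short* if it has at most $K^{-3}V$ entries. By (12), (13) and Markov's inequality, the code of $\mathcal T$ is short with probability $1-o(1)$. There are $\exp(O_\delta(KL))$ possible labels, so
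$$\text{there are at most }\exp(V/K)\text{ short codes.} \tag{14}$$
This finite collection of codes does not depend on $X$.

### Step 4. The code predicts $\mathbf n$

Let $(a,d)$ be good and let $p\in\mathcal P$. The *type* of $dp$ is $\sigma=(s,v)$, where
$$s=\lfloor\log_2(dp)\rfloor-h,\qquad v=\lfloor u\,dp/2^s\rfloor.$$
We have $P\le2^s\le P^4$ and $v=O_\delta(1)$, so there are $O_\delta(K)$ types.

Write $[t]_s=2^s\lfloor t/2^s\rfloor$. For $\mathcal U\subset\mathcal V$ and $t\in\mathbb Z$, put
$$A(\mathcal U;t,a,p,d)=\sum_{\substack{n_i\in\mathcal U\cap S_i\\ p\mid n_i,\ \gcd(a,n_i)=d}}^{*}F\Big(\frac{t(n_1)-[t]_s}{dp},\dots,\frac{t(n_k)-[t]_s}{dp}\Big).$$
Put $A=0$ if $(a,d)$ is not good. Next define
$$A_\sigma(\mathcal U;t,a,p)=\sum_{\substack{d\mid a\\ dp\text{ of type }\sigma}}\pi_a(d)\,A(\mathcal U;t,a,p,d),$$
$$\phi_\sigma(t,a,p)=\min\Big(\eta^{-k}A_\sigma(\mathcal T;t,a,p),\ \frac{C_1}{\delta K}\Big),$$
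$$Z(t,a,p)=\sum_{\sigma=(s,v)}\big(\phi_\sigma(t,a,p)-\phi_\sigma(t+v2^s,a,p)\big).$$
**The function $Z$ is determined by the code of $\mathcal T$.** We claim that
$$\mathbb EZ(\mathbf t,\mathbf a,\mathbf p_1)\ge\varepsilon-O(\sqrt\delta)-o(1). \tag{15}$$

For $j=0,1$, abbreviate
$$A^j(d)=A(\mathcal V;\mathbf t+jv2^s,\mathbf a,\mathbf p_1,d),\qquad A^j_\sigma(\mathcal U)=A_\sigma(\mathcal U;\mathbf t+jv2^s,\mathbf a,\mathbf p_1),$$
where $(s,v)$ is the type of $d\mathbf p_1$ in the first formula and is $\sigma$ in the second.

*Comparison with $G$.* Each $n_i$ occurring in $A^j(\mathbf d)$ equals $\mathbf d\mathbf p_1m_i$ for some $m_i\in S_i$. We have $m_i\ne\mathbf m$, because $\gcd(\mathbf a,\mathbf n)=\mathbf a\ne\mathbf d$. The corresponding argument of $F$ is within $3\delta$ of $(m_i-\mathbf m)/H-ju$. Hence
$$A^j(\mathbf d)\ll|\mathcal N(\mathbf m)|^k.$$

Suppose that $(\mathbf a,\mathbf d)$ is good, and that every $m'\in\mathcal N(\mathbf m)$ is coprime to $\mathbf b$ and has $\mathbf d\mathbf p_1m'$ typical. Then no tuple is missed, and
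$$A^0(\mathbf d)-A^1(\mathbf d)=G(\mathbf m)+O(\delta|\mathcal N(\mathbf m)|^k).$$

These assumptions fail with probability $O(\delta)+o(1)$. For goodness this is Lemma 6. For the neighbours, fix the $\mathbf p_j$ and apply (6) with $R=\prod_{\mathcal R}q^2$ and $R'=\prod_{\mathcal R\cup\mathcal P}q$. Up to a constant factor, we may then treat $\mathbf m\bmod R$ and $m'\bmod R'$ as independent and uniform. In that model,
$$\mathbb P(\gcd(\mathbf b,m')>1)\le\sum_{q>y_0}q^{-2}\ll\delta.$$
Also $\omega^*(\mathbf d\mathbf p_1m')$ is a sum of independent indicators with mean $\Lambda L+O(1)$, so $\mathbf d\mathbf p_1m'$ is typical with probability $1-o(1)$.

By (5), (8) and Cauchy–Schwarz, $\mathbb E[A^0(\mathbf d)-A^1(\mathbf d)]\ge\varepsilon-O(\sqrt\delta)-o(1)$. Since the conditional law of $\mathbf d$ is $\pi_{\mathbf a}$, this says that
$$\mathbb E\sum_\sigma\big(A^0_\sigma(\mathcal V)-A^1_\sigma(\mathcal V)\big)\ge\varepsilon-O(\sqrt\delta)-o(1). \tag{16}$$
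For the same reason, $\Xi_j=\sum_d\pi_{\mathbf a}(d)A^j(d)^2$ satisfies $\mathbb E\,\Xi_j\ll1$.

*Truncation.* For fixed $\mathbf p_1$, divisors giving the same type lie within a factor $2$ of each other. The last condition in (2) and Cauchy–Schwarz give
$$\sum_\sigma A^j_\sigma(\mathcal V)^2\le\frac{C_1}K\,\Xi_j.$$
So truncating each $A^j_\sigma(\mathcal V)$ at $C_1/(\delta K)$ changes their sum by at most $\delta\,\Xi_j$.

*Sampling.* Condition on everything except $\mathcal T$. The terms of $A^j_\sigma(\mathcal T)$ for different $d$ involve disjoint subsets of $\mathcal V$, because $\gcd(\mathbf a,n_i)=d$. They are therefore independent. The sampled version of $A^j(d)$, multiplied by $\eta^{-k}$, has mean $A^j(d)$ and second moment at most $\eta^{-k}A^j(d)^2$. By the third condition in (2),
$$\sum_\sigma\mathbb E_{\mathcal T}\big|\eta^{-k}A^j_\sigma(\mathcal T)-A^j_\sigma(\mathcal V)\big|\ll_\delta\big(K\cdot\eta^{-k}K^{-4k-2}\,\Xi_j\big)^{1/2}=(\Xi_j/K)^{1/2}.$$
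Truncation is $1$-Lipschitz, so (15) follows from (16).

Now fix $\delta$ so small that the right side of (15) is eventually at least $\varepsilon/2$. Call a triple $(t,a,p)$ with $0\le t<M$ *flagged* if $Z(t,a,p)\ge\varepsilon/4$.

Since $Z=O_\delta(1)$, the triple $(\mathbf t,\mathbf a,\mathbf p_1)$ is flagged with probability at least $2\alpha$, for some $\alpha>0$ independent of $J$ and $y$. By symmetry the same holds for each $\mathbf p_j$. Therefore
$$\mathbb P\big((\mathbf t,\mathbf a,\mathbf p_j)\text{ is flagged for at least }\alpha J\text{ indices }j\big)\ge\alpha. \tag{17}$$

### Step 5. Few triples are flagged

Fix any code, and fix $a$ and $p$. Write $Z(\cdot,a,p)=\sum_s\psi_s$, where $\psi_s$ collects the types with first coordinate $s$. The function $\psi_s$ is constant on dyadic blocks of length $2^s$. By telescoping, its sum over any interval of integers is $O_\delta(2^s/K)$.

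Let $E_i$ denote averaging over dyadic blocks of length $2^i$. Then $(E_i-E_{i+1})\psi_s=0$ for $i<s$, and $E_i\psi_s=O_\delta(2^{s-i}/K)$ for $i\ge s$. So the dyadic martingale of $Z(\cdot,a,p)$ on $[0,M)$ has mean $O_\delta(1/K)$. It has $\log_2M=O_\delta(K)$ increments, each of size $O_\delta(1/K)$. Azuma's inequality gives
$$\#\{t:(t,a,p)\text{ is flagged}\}\le\beta^2M,\qquad\beta=y^{-c}, \tag{18}$$
with $c>0$ independent of $J$, $y$ and the code.

Call $(t,a)$ *crowded* if
$$\sum_{p:\ (t,a,p)\text{ flagged}}\frac1p>\beta.$$
This requires $a\le P$. By (18), each $a$ has at most $\mathcal L\beta M$ crowded values of $t$. Since always $2^s\ge P$, these values form a union of dyadic blocks $I$ of length $P$.

Let $N_x(I,a)$ count the multiples of $a$ in $\mathcal A$ with position in $I$. For $a\le P$, Lemma 5 gives $\int N_x(I,a)^2\,d\nu\ll(P/a)^2$. For every code, Cauchy–Schwarz gives
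$$\sum_{(I,a)\text{ crowded}}N_x(I,a)\le\Big(\mathcal L\beta M\sum_{a\le P}\frac1a\Big)^{1/2}\Big(\sum_{I\subset[0,M),\ a\le P}\frac aP\,N_x(I,a)^2\Big)^{1/2}.$$
The right side does not depend on the code, and its $\nu$-mean is $O_\delta(\beta^{1/2}MK)$. By (13),
$$\mathbb P\big(\mathbf n\text{ typical},\ (\mathbf t,\mathbf a)\text{ crowded}\big)\le K^{O(1)}\beta^{1/2}=o(1). \tag{19}$$

### Step 6. The contradiction

Put $J'=\lceil30C_1/c\rceil$, and now fix $J\ge J'/\alpha$. For a code $\mathfrak c$, let $\mathcal C_{\mathfrak c}$ be the set of pairs $(t,\,ap_1\cdots p_{J'})$ for which $(t,a)$ is not crowded and every $(t,a,p_j)$ is flagged. Then
$$\sum_{(t,r)\in\mathcal C_{\mathfrak c}}\frac1r\le MP\beta^{J'}\le M^{-4}. \tag{20}$$
Say that $\mathfrak c$ *captures* $n$ if $(t(n),r)\in\mathcal C_{\mathfrak c}$ for some $r\mid n$. Since $\mathbf a\mathbf p_1\cdots\mathbf p_J\mid\mathbf n$, (17) and (19) show that
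$$\mathbb P(\mathbf n\text{ is typical, and the code of }\mathcal T\text{ is short and captures }\mathbf n)\ge\alpha-o(1). \tag{21}$$

Put $N=\lceil V/K\rceil\le M$. Let $\mathcal E$ be the set of $x$ for which some short code captures at least $N$ elements of $\mathcal A$. Apply Lemma 5 **to $N$-tuples**; this is allowed because $N$ is fixed as $X\to\infty$. With (14) and (20), it gives
$$\nu(\mathcal E)\le e^N(CN)^{2N}M^{-4N}\le M^{-N}.$$
By (12), (13) and Cauchy–Schwarz, the probability in (21) is at most
$$\frac{K^{o(1)}}V\Big(N+\int_{\mathcal E}|\mathcal V(x)|\,d\nu\Big)\le K^{o(1)}\big(K^{-1}+M^{-N/2}\big)=o(1).$$
This contradicts (21). ∎

## 5. Proof of Theorem 4

For a bounded, compactly supported function $\varphi$ on $\mathbb R^{k+1}$, put
$$R(\varphi)=\int\sum_{n_i\in S_i}^{*}\varphi\Big(\frac{n_0-x}H,\dots,\frac{n_k-x}H\Big)\,d\nu(x).$$
Let $\varphi_0$ on $\mathbb R$ and $\varphi'$ on $\mathbb R^k$ be nonnegative, compactly supported and Lipschitz. We first show that, for $k\ge1$ and fixed $u$,
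$$R(\varphi_0\otimes\varphi')=R(\varphi_0(\cdot+u)\otimes\varphi')+o(1). \tag{22}$$

**Exact invariance.** Let $n^\flat$ be $n$ with all its prime factors in $\mathcal Q\cap[1,w]$ removed, and put $S_i'=\{n:n^\flat\in S_i\}\subset\mathcal A$. For fixed $w$, the set $S_i\triangle S_i'$ is negligible. Indeed, (D) handles each fixed value of $n/n^\flat$, and Lemma 5 handles the $n$ divisible by a high power of some $q\le w$.

Let $w=w(X)\to\infty$ slowly enough. By Cauchy–Schwarz and Lemma 5, replacing the $S_i$ by the $S_i'$ changes each side of (22) by $o(1)$. By (M), the sets $S_i'$ satisfy the hypotheses of Proposition 7.

Take
$$F(v_1,\dots,v_k)=\int\varphi_0(t)\,\varphi'(t+v_1,\dots,t+v_k)\,dt.$$
Integrating over $x$ first gives
$$R(\varphi_0(\cdot+u)\otimes\varphi')=\frac{H\Sigma}{\log W}\,\mathbb E\Psi_u(\mathbf m_0)+o(1).$$
So (22) follows from Proposition 7.

**Logarithmic averages.** Average (22) over $u\in[-T,0]$, using dominated convergence. This replaces $\varphi_0$ by $T^{-1}(\int\varphi_0)1_{(0,T]}$, up to an error $O(1/T)$ supported within $O(1)$ of the endpoints. Dropping the condition that $n_0$ differ from the other $n_i$ also costs $O(1/T)$.

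By (M), the quantity $T^{-1}\#(S_0\cap(x,x+TH])$ tends to $\mu_0$ in $L^1(\nu)$ as $X\to\infty$ and then $T\to\infty$. It is uniformly bounded in $L^4(\nu)$, by Lemma 5 and Minkowski's inequality, so it also converges in $L^2(\nu)$. Hence
$$R(\varphi_0\otimes\varphi')=\mu_0\Big(\int\varphi_0\Big)R'(\varphi')+o(1),$$
where $R'$ is defined using $S_1,\dots,S_k$. The case $k=0$ follows directly from (M). By induction on $k$, and by approximating intervals from above and below, we obtain
$$R(1_{I_0\times\cdots\times I_k})\to U_\infty:=\prod_i\mu_i|I_i|. \tag{23}$$

**Almost all scales.** Let $U(x)$ be the integrand in (23), and put $U_T(x)=T^{-1}\int_0^TU(x+vH)\,dv$. When $|v-v'|$ exceeds a constant, (23) for $2k+2$ points gives
$$\int U(x+vH)\,U(x+v'H)\,d\nu\to U_\infty^2.$$
For the remaining $v,v'$, this integral is bounded by Lemma 5. Therefore
$$\limsup_{X\to\infty}\int|U_T-U_\infty|^2\,d\nu\ll1/T.$$
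For $Y\in[X/W,X]$, the averages of $U$ and $U_T$ over $[0,Y]$ differ by $o(1)$. They are bounded, by Lemma 5 and the trivial bound for $x\le\sqrt X$. Fubini's theorem now gives
$$\int\Big|\frac1Y\int_0^YU(x)\,dx-U_\infty\Big|\,d\nu(Y)\le\int|U_T-U_\infty|\,d\nu+o(1).$$
Letting $T\to\infty$ shows that the left side tends to zero.

Since $H(Y)\sim H(X)$, we may replace $H(X)$ by $H(Y)$ after slightly enlarging or shrinking the $I_i$. This holds for all sequences $X,W\to\infty$ with $W\le\log X$, which implies (1). ∎

**Passing to other statistics.** Suppose countably many functions $A_j(Y)$ converge at almost all scales. Suppose a bounded function $A(Y)$ tends to $A_\infty$ along every sequence $Y\to\infty$ on which all the $A_j$ tend to their limits. Then $A\to A_\infty$ at almost all scales. Indeed, for each $\epsilon>0$ there is a $j_0$ such that $|A(Y)-A_\infty|<\epsilon$ whenever $Y>j_0$ and $A_1(Y),\dots,A_{j_0}(Y)$ are within $1/j_0$ of their limits.

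Apply this to the averages in Theorem 4, for finitely many disjoint admissible sets and all intervals with rational endpoints. Take $x$ uniform in $[0,Y]$. Along any sequence on which these averages have their stated limits, the method of moments shows that the point processes $(S_i-x)/H(Y)$ converge to independent Poisson processes of intensities $\mu_i$. All moments of the counts in bounded intervals remain bounded.

## 6. Quadratic forms

Let $\Delta$ be the discriminant of $f$, let $\chi_\Delta$ be its Kronecker symbol, and put $g_0=8|\Delta|g$. Take
$$\mathcal I=\{p\nmid g_0:\chi_\Delta(p)=-1\},\qquad\mathcal Q=\{p\equiv1\bmod g_0\},\qquad H(x)=\sqrt{\log x}/B.$$
We use the following special case of [MR, Theorem 1.9].

**Theorem (Matomäki–Radziwiłł).** *Let $\phi$ be multiplicative, possibly depending on $X$, with $|\phi|\le1$. Suppose that, outside a fixed finite set of primes, $|\phi(p)|=1$ when $\chi_\Delta(p)=1$ and $\phi(p)=0$ when $\chi_\Delta(p)=-1$. Then there is $t=t(\phi,X)\in[-X,X]$ such that, with $H=H(X)$,*
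$$\frac1T\sum_{x<n\le x+TH}\phi(n)-\frac1{TH}\int_x^{x+TH}v^{it}\,dv\cdot\frac HX\sum_{X<n\le2X}\phi(n)n^{-it} \tag{24}$$
*tends to zero in probability, for $x$ uniform in $[X,2X]$, as $X\to\infty$ and then $T\to\infty$. If $\phi$ is real, one may take $t=0$.*

When $\phi$ is supported on $\mathcal A$, Lemma 5 upgrades this to convergence in mean.

### Proof of Theorem 1

Let $\mathcal M$ be the set of integers coprime to $g_0$ in which every prime of $\mathcal I$ occurs to an even power. For a character $\chi$ modulo $g_0$, put $\phi=\chi1_{\mathcal M}$. The square of the Dirichlet series of $\phi$ is $L(s,\chi)L(s,\chi\chi_\Delta)$ times an Euler product that converges absolutely for $\Re s>1/2$.

If $\chi$ or $\chi\chi_\Delta$ is principal, then $\phi=1_{\mathcal M}$. We take $t=0$, and the main term in (24) tends to a positive constant by the Selberg–Delange method. Otherwise, Perron's formula and the Vinogradov–Korobov zero-free region show that the main term is $o(1)$, uniformly for $|t|\le X$. By orthogonality, the part of $\mathcal M$ in any reduced class $c'\bmod g_0$ with $\chi_\Delta(c')=1$ satisfies (M) with positive intensity. The other classes do not meet $\mathcal M$.

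Let $\widetilde S\subset\mathcal A$ be the set of positive integers represented by $f$ over every $\mathbb Z_p$. Equivalently, these are the integers represented by the genus of $f$. Bernays proved that $\widetilde S\setminus S_f$ is negligible ([Be]; see also [He, §2]).

Fix a class $c\bmod g$ that meets $S_f$, and let $\widetilde S_c$ be the part of $\widetilde S$ in this class. Write $n=n_0n_1$ with $n_0\mid g_0^\infty$ and $(n_1,g_0)=1$. For $p\mid g_0$, an integer congruent to $1$ modulo $g_0$ is the square of a unit in $\mathbb Z_p$. So $n\in\widetilde S_c$ if and only if $n_1\in\mathcal M$ and $n_1\bmod g_0$ lies in a set of classes depending only on $n_0$ and $c$.

This description gives (D). It also gives (M) for the part of $\widetilde S_c$ with each fixed $n_0$, with positive intensity for at least one $n_0$. For $p\mid g_0$ and fixed $j$, only $O(x/(p^jH(x)))$ elements of $\mathcal A$ up to $x$ are divisible by $p^j$. So large values of $n_0$ contribute arbitrarily little. Hence $\widetilde S_c$ is admissible, and so is $\widetilde S_c\cap S_f$. The intensities $\mu(c)$ sum to $1$.

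By the end of Section 5, we may work along a sequence of $Y$ on which $(S_f-x)/H(Y)$, marked by residues modulo $g$, converges to a unit Poisson process with independent marks of law $\mu$. Part (a) follows at once.

For (b), count the $s_n\in(x,x+H(Y)]$ that satisfy the stated conditions. This is a functional of the marked configuration which is almost surely continuous for the Poisson process. It is bounded by the number of points in a unit interval, so it is uniformly integrable. Its mean therefore tends to the Poisson value $\prod\mu(c_i)\prod(1-e^{-\tau_i})$. That mean is the proportion in (b), up to $o(1)$. ∎

### Proof of Theorem 3

Let $S$ be the set of sums of two squares, and take $g=1$. Put $\ell(x)=\frac12\log\log x$ and
$$S^z=\{n\in S:\ n\ge3,\ \omega(n)>\ell(n)+z\sqrt{\ell(n)}\}.$$
We show that $S^z$ is admissible with intensity $1-\Phi(z)$.

Fix a real $\xi$. Put $\ell=\ell(X)$, $w=e^{i\xi/\sqrt\ell}$, $\gamma=e^{-\xi^2/2}$ and $\phi(n)=1_S(n)w^{\omega(n)}$. The Selberg–Delange method gives $\sum_{n\le x}\phi(n)\sim Bx(\log x)^{w/2-1}$ for $X\le x\le2X$. So, uniformly for $1\le v\le2$,
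$$e^{-i\xi\sqrt\ell}\,\frac HX\sum_{X<n\le vX}\phi(n)\to(v-1)\gamma. \tag{25}$$

Averaging (24) over $x$ gives $\gamma\ll(1+|t|)^{-1}+o(1)$, so $t$ is bounded. We can then evaluate the twisted sum in (24) from (25) by partial summation. Averaging (24) again gives
$$\gamma=\gamma\,\Big|\int_1^2v^{it}\,dv\Big|^2+o(1),$$
which forces $t\to0$. Hence, as $X\to\infty$ and then $T\to\infty$,
$$\frac1T\sum_{n\in S\cap(x,x+TH]}\exp\Big(i\xi\,\frac{\omega(n)-\ell}{\sqrt\ell}\Big)\to e^{-\xi^2/2}$$
in mean over $x\in[X,2X]$. Fourier inversion gives the corresponding statement for smooth compactly supported test functions. Together with the case $\xi=0$, this gives (M) for $S^z$, with intensity $1-\Phi(z)$.

For any $\epsilon>0$, the exceptional set in (D) lies in $S^{z-\epsilon}\setminus S^{z+\epsilon}$, apart from finitely many elements. So (D) holds as well. By Section 5, the proportion of $x\le Y$ for which $(x,x+\tau H(Y)]$ misses $S^z$ tends to $\exp(-\tau(1-\Phi(z)))$ at almost all scales.

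For $n\in S$, the number of representations is $r(n)=4\prod_{p\equiv1\,(4)}(v_p(n)+1)$. Thus $\log_2r(n)-\omega(n)$ is bounded in terms of the largest square dividing $n$. The elements of $S$ divisible by a square exceeding $R$ have upper relative density $O(R^{-1/2})$. Hence $\log_2r(n)=\omega(n)+o(\sqrt{\ell(n)})$ outside a negligible set.

The number of elements of $S$ in $(x,x+\tau H(Y)]$ has bounded mean. So, apart from a proportion $o(1)$ of $x$, the inequality in Theorem 3 holds if the interval misses $S^{z-\epsilon}$ and fails if it meets $S^{z+\epsilon}$. Letting $\epsilon\to0$ completes the proof. ∎

**Norm forms.** Theorem 1 with $g=1$ also holds for the positive norms of algebraic integers in any number field $E\ne\mathbb Q$, with $H$ their mean spacing. Take $\mathcal I$ to be the primes that are not norms of ideals, and $\mathcal Q$ the primes that split completely in the narrow Hilbert class field of $E$. Chebotarev's theorem gives the prime sums required in Section 2. Each prime ideal above $q\in\mathcal Q$ has a generator of norm $q$, which gives (D). Finally, [MR, Theorem 1.4] gives the asymptotic count of such norms in almost all intervals that are long compared with the mean spacing. With Lemma 5, this gives (M).
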